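\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\Ucal{\mathcal U}
\newcommand\Vcal{\mathcal V}
\newcommand\Tcal{\mathcal T}
\newcommand\Ncal{\mathcal N}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title{Finite-time blow-up of the self-interacting Dirac field:\\
self-similar singularities and the U(1) Higgs model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the nonlinear Dirac equation $i\gamma^\mu\del_\mu\psi=f(\psi^*\gamma^0\psi)\psi$ forms singularities in finite time. If $f$ is any real polynomial of degree at least two, then in every dimension there are smooth, compactly supported data of arbitrarily small charge whose solution blows up. The singularity persists when this equation is coupled to a $U(1)$ gauge field and a Higgs field with broken symmetry. We also treat the cubic (Soler) equation in three space dimensions, which is the formal limit of the $U(1)$ Higgs model for a heavy Higgs boson. For any mass and either sign of the coupling, we obtain blow-up from compactly supported data in $H^s$ for some $s>1$, that is, above the critical regularity. All of these singularities are asymptotically self-similar, with a logarithmically rotating phase.
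\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\paragraph*{Main objective.}
Dong, LeFloch, and Wyatt \cite{DLW}, following Tsutsumi \cite{Ts1,Ts2}, proved that the ground state of the $U(1)$ Higgs model coupled to a Dirac field is stable under small perturbations. Without the Dirac field, global existence requires no smallness, since the energy is positive; see Eardley and Moncrief \cite{EM}. The energy of a Dirac field has no sign. Its positive conserved quantity is the charge, and this is the quantity that \cite{DLW} evaluates on hyperboloids.

It is therefore natural to ask whether a Dirac field with a dynamically generated mass can become singular. We show that it can when the mass depends on the field through a contact interaction, with or without the Higgs and gauge fields.

\paragraph*{The models of interest.}
Let $\gamma^0,\dots,\gamma^n$ be Dirac matrices, and set $\beta=\gamma^0$ and $\alpha^j=\gamma^0\gamma^j$. The matrices $\beta,\alpha^j$ are Hermitian, anticommute, and square to the identity. Given a real polynomial $f$, the {\bf nonlinear Dirac equation} on $\RR^{1+n}$ is
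\begin{equation}\label{NLD}
\del_t\psi+\alpha^j\del_j\psi=-i f(\psi^*\beta\psi)\,\beta\psi .
\end{equation}
It is Lorentz invariant and conserves the charge $\|\psi\|_{L^2}^2$, and $f(0)$ is the mass. When $\deg f=1$, this is the Soler model \cite{Soler}, called the Gross--Neveu model if $n=1$.

For $n=3$ we also consider the {\bf $U(1)$ Higgs model with a contact term}. With $D_j=\del_j-iqA_j$, it reads in temporal gauge
\begin{equation}\label{Higgs}
\begin{aligned}
\del_t\psi+\alpha^jD_j\psi&=-i\big(g|\phi|^2+f(\psi^*\beta\psi)\big)\beta\psi,\\
\del_t^2\phi-D_jD_j\phi&=-2\lambda\big(|\phi|^2-|\phi_0|^2\big)\phi-g\,(\psi^*\beta\psi)\,\phi,\\
\del_tA=-E,\qquad \del_tE_j&=(\operatorname{curl}\operatorname{curl}A)_j-q\big(\psi^*\alpha^j\psi+2\Im(\bar\phi D_j\phi)\big),\\
\operatorname{div}E&=q\big(|\psi|^2-2\Im(\bar\phi\,\del_t\phi)\big).
\end{aligned}
\end{equation}
The ground state is $(\psi,\phi,A,E)=(0,\phi_0,0,0)$. Up to sign conventions, the model of \cite{DLW} is the case $f=0$. If in that case we drop the gauge field and the derivatives of $\phi$, as is appropriate for a heavy Higgs boson, then $|\phi|^2=|\phi_0|^2-g\,\psi^*\beta\psi/(2\lambda)$. The Dirac equation then formally becomes the Soler model.

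\paragraph*{Earlier work.}
For $n=3$ and $\deg f=1$, the critical space is $H^1$. Escobedo and Vega \cite{EV} proved local well-posedness in $H^s$ for $s>1$. Small data in the critical space give global solutions, by Bejenaru and Herr \cite{BH} in the massive case and by Bournaveas and Candy \cite{BC} in the massless case. Special classes of large global solutions were found by Bachelot \cite{Ba}, Candy and Herr \cite{CH}, and Dong, Li, and Zhao \cite{DLZ}. For $n=1$ and $\deg f=1$, solutions of any size are global; see Huh \cite{Huh} and Zhang and Zhao \cite{ZZ}.

D'Ancona and Okamoto \cite{DO} proved blow-up for a Dirac equation without phase invariance, where the charge is not conserved. The closest work to ours is by Huh and Pelinovsky \cite{HP}. For a class of equations on the line that contains the pure powers in \eqref{NLD}, they ruled out bounded self-similar profiles with a real exponent, and they read this as evidence against self-similar singularities. To our knowledge, no solution of \eqref{NLD} was known to blow up from data of subcritical regularity, for any $f$ and $n$.

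\paragraph*{Blow-up from smooth data.}
Smooth compactly supported data for \eqref{NLD} have a unique maximal smooth solution, which continues as long as it remains bounded.

\begin{theorem}[Blow-up for the nonlinear Dirac equation]\label{thm1}
Let $n\ge1$, let $f$ be a real polynomial of degree $k\ge2$, and let $\eps>0$. There exists $\psi_0\in C_c^\infty(\RR^n)$, supported in $\{|x|<\eps\}$ and with $\|\psi_0\|_{L^2}<\eps$, for which the solution of \eqref{NLD} blows up in finite time.

More precisely, there are $\omega\neq0$, $\theta>0$, $T\in(0,\eps)$, and a spinor $\Psi\in C^\infty([-1,1])$ with $\Psi(0)\neq0$ with the following property. The data determine a smooth solution in the cone $\{0\le t<T,\ |x|\le T-t\}$, and there
\begin{equation}\label{asym}
\psi(t,x)=(T-t)^{-\frac1{2k}+i\omega}\Big(\Psi\Big(\frac{x^1}{T-t}\Big)+O\big((T-t)^\theta\big)\Big).
\end{equation}
\end{theorem}

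Together with \cite{Huh,ZZ}, this settles the problem on the line: all smooth solutions are global if and only if $\deg f\le1$.

\begin{theorem}[Blow-up for the Higgs model with a contact term]\label{thm2}
Let $q\ne0$, $\phi_0\ne0$, $\lambda,g\in\RR$, and let $f$ be a real polynomial of degree $k\ge2$. There exist smooth data for \eqref{Higgs}, satisfying the constraint and equal to the ground state outside a compact set, which admit no global smooth solution. In a backward light cone, the Dirac field satisfies \eqref{asym}.
\end{theorem}

\paragraph*{The cubic equation.}
Here the profile has limited smoothness on the light cone.

\begin{theorem}[Blow-up for the Soler model]\label{thm3}
There exists $s_0\in(1,3/2)$ with the following property. Let $n=3$ and $f(\xi)=M+c\,\xi$, with $M\in\RR$ and $c\ne0$, and let $1<s<s_0$. Then there is a bounded, compactly supported $\psi_0\in H^s(\RR^3)$ whose maximal solution of \eqref{NLD} in $C_tH^s\cap L^2_{t,\mathrm{loc}}L^\infty_x$ has a finite lifespan $T_*$, and $\|\psi(t)\|_{H^s}\to\infty$ as $t\to T_*$.
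\end{theorem}

\begin{remark}
Two questions remain open. We do not know whether the cubic equation blows up from $C^\infty$ data, and our proof gives no explicit value of $s_0$. We also do not know whether \eqref{Higgs} blows up when $f=0$. Theorem \ref{thm2} does apply to $f(\xi)=c\,\xi^2$ for every $c\neq0$, although this term is only of fifth order at the ground state.
\end{remark}

\paragraph*{Strategy of proof and new insights.}
We look for self-similar solutions with a complex exponent, as is customary for Schr\"odinger equations. The difficulty is smoothness across the backward light cone, where the incoming component of the spinor is in general singular. For a Dirac field, the exponents of this singularity depend on the solution itself, and the rotating phase can make them real and distinct.

For $k\ge2$, the behavior near the cone is governed by a damped oscillator with a saddle point. We choose $\omega$ so that one exponent at the saddle is close to $1$. The solution that is analytic on the cone then leaves the saddle within a thin layer and spirals into a linear regime. Its phase at the center winds arbitrarily many times as the resonance is approached, and this lets us meet the condition at the center. For $k=1$ there is no such layer. Instead we split the double exponent $1/2$ of the free radial equation and remove the less regular mode by shooting.

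Several ideas come from other equations. Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS} obtained smooth profiles by tuning an exponent near an integer. Infinite families of profiles indexed by a winding number appear in Bizo\'n \cite{Bi}, and profiles with limited smoothness on the cone in Christodoulou \cite{Ch}. Our stable manifold argument follows the scheme of Donninger \cite{Do} and of \cite{MRRS}. Solving backward from an accurate approximate solution is also a known device; see for instance Shao, Wei, and Zhang \cite{SWZ}.

\paragraph*{Outline of this paper.}
Section \ref{sec2} constructs the smooth profiles, and Section \ref{sec3} shows that they persist under lower-order couplings. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec4}. Sections \ref{sec5} and \ref{sec6} treat the cubic equation. In the proofs the singularity is placed at $t=0$, and we write $\tau=-t>0$.

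\section{Smooth self-similar solutions}\label{sec2}

\subsection{Planar symmetry}

Fix a unit spinor $e$ with $\alpha^1e=e$. Then $\alpha^1\beta e=-\beta e$. For functions $u,v$ of $t$ and $x=x^1$, set
\begin{equation}\label{planar}
\psi=2^{-1/2}(v\,e+u\,\beta e),\qquad\text{so that}\qquad \psi^*\beta\psi=\Re(u\bar v).
\end{equation}
Equation \eqref{NLD} becomes
\begin{equation}\label{1D}
(\del_t-\del_x)u=-if\big(\Re(u\bar v)\big)v,\qquad(\del_t+\del_x)v=-if\big(\Re(u\bar v)\big)u.
\end{equation}
In this section $f(\xi)=c\,\xi^k$ with $c\neq0$ and $k\ge2$. We put
\[
\nu=\frac1{2k}\le\frac14,\qquad \mu=-\nu+i\omega,\qquad y=\frac x\tau .
\]
The pair $(u,v)=\tau^\mu(U(y),V(y))$ solves \eqref{1D} if and only if
\begin{equation}\label{prof}
(1-y)U'=-\mu U+iSV,\qquad(1+y)V'=\mu V-iSU,\qquad S=c\big(\Re(U\bar V)\big)^k.
\end{equation}

\begin{proposition}[Smooth profiles]\label{prop-prof}
There exist $\omega\ne0$ and a solution $U,V\in C^\infty([-1,1])$ of \eqref{prof} with $U(0)=V(0)\neq0$.
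\end{proposition}

\subsection{Analytic solutions at a singular point}

We write $D=\zeta\,d/d\zeta$. The following standard lemma is stated so that it allows the eigenvalue $1$.

\begin{lemma}\label{Fuchs}
Let $H(X,\zeta)\in\RR^d$ be real-analytic near the origin, with $H(0,0)=0$. Assume that $J=\del_XH(0,0)$ has no eigenvalue in $\{2,3,\dots\}$ and that $X_1$ satisfies $(1-J)X_1=\del_\zeta H(0,0)$. Then $DX=H(X,\zeta)$ has an analytic solution $X=\zeta X_1+O(\zeta^2)$ near $\zeta=0$.

Suppose that $H$ and $X_1$ depend continuously on a parameter in a compact set, with $H$ holomorphic on a fixed complex neighborhood of the origin. Then the solution exists on a fixed interval and depends continuously on the parameter.
\end{lemma}

\begin{proof}
Write $H=JX+\zeta\,\del_\zeta H(0,0)+H_2(X,\zeta)$ and $X=\zeta X_1+Y$, with $Y=\sum_{m\ge2}Y_m\zeta^m$. The equation becomes
\[
Y=(D-J)^{-1}H_2(\zeta X_1+Y,\zeta).
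\]
We use the Banach algebra norm $\sum|Y_m|\varrho^m$. The matrices $(m-J)^{-1}$, $m\geq2$, are uniformly bounded, and $H_2$ vanishes to second order. On the ball of radius $\varrho$, the right-hand side therefore has norm $O(\varrho^2)$ and Lipschitz constant $O(\varrho)$. For small $\varrho$ it is a contraction, uniformly in the parameter.
\end{proof}

\subsection{Construction of the profiles}

\begin{proof}[Proof of Proposition \ref{prop-prof}]
Multiplying $(U,V)$ by a positive constant changes $|c|$, and complex conjugation changes $(c,\omega)$ into $(-c,-\omega)$. We may thus take $c=2$.

\medskip\noindent{\bf Step 1. Reduction.}
The system \eqref{prof} is regular on $(-1,1)$ and invariant under $(U,V)(y)\mapsto(V,U)(-y)$. It therefore suffices to find a smooth solution on $[0,1]$ with $U(0)=V(0)\neq0$. Set
\[
\zeta=\frac{1-y}{1+y},\qquad(U,V)=(1+y)^\mu(\Ucal,\Vcal)(\zeta),\qquad z=\xi+i\eta=\Ucal\bar\Vcal .
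\]
Then \eqref{prof} is the case $\delta=1$ of
\begin{equation}\label{UV}
D\Ucal=\mu\,\Ucal-i\xi^k\Vcal,\qquad D\Vcal=i\delta\zeta\,\xi^k\Ucal .
\end{equation}
Suppose that, for some $\delta,\zeta_*>0$, a smooth solution of \eqref{UV} on $[0,\zeta_*]$ satisfies
\begin{equation}\label{match}
\sqrt{\delta\zeta_*}\;\Ucal(\zeta_*)=\Vcal(\zeta_*)\ne0 .
\end{equation}
Choose $a,b>0$ with $(ab)^k=a/b=\sqrt{\delta\zeta_*}$. Then $(a\,\Ucal(\zeta_*\zeta),b\,\Vcal(\zeta_*\zeta))$ solves \eqref{UV} with $\delta=1$ on $[0,1]$, and its two components agree at $\zeta=1$. Hence it is enough to achieve \eqref{match}.

With $p=|\Vcal|^2$, the system \eqref{UV} gives
\begin{equation}\label{zp}
Dz=\mu z-i\xi^kN,\qquad Dp=-2\delta\zeta\,\xi^k\eta,\qquad N:=p+\delta\zeta\,\frac{|z|^2}p .
\end{equation}
Conversely, take a smooth solution of \eqref{zp} with $p>0$ and $p(0)=1$. We recover a smooth solution of \eqref{UV} by solving $\Vcal'=i\delta\xi^k(z/p)\Vcal$, $\Vcal(0)=1$, and setting $\Ucal=z\Vcal/p$.

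The function $j=p-\delta\zeta|z|^2/p$ satisfies
\begin{equation}\label{jj}
Dj=-(1-2\nu)\,\delta\zeta\,|z|^2/p ,
\end{equation}
and \eqref{match} means that $j(\zeta_*)=0$ and that $z(\zeta_*)$ is real and positive. For $\omega>0$, the first equation in \eqref{zp} is equivalent to
\begin{equation}\label{osc}
D^2\xi+2\nu D\xi+|\mu|^2\xi=\omega N\xi^k,\qquad\eta=-(D+\nu)\xi/\omega .
\end{equation}

\medskip\noindent{\bf Step 2. The analytic solution near resonance.}
For small $\delta\ge0$, define $\omega=\omega(\delta)>0$ by
\begin{equation}\label{res}
(k-1)|\mu|^2=1+2\nu+\delta .
\end{equation}
This is possible since $(k-1)\nu^2<1$. Note that $\omega\ge\omega_0:=\omega(0)>0$. At $\zeta=0$, the system \eqref{zp} has the equilibrium
\[
p=1,\qquad z_*=\xi_*+i\eta_*,\qquad \xi_*=(|\mu|^2/\omega)^{1/(k-1)},\qquad\eta_*=-\nu\xi_*/\omega<0 .
\]
The eigenvalues of its linearization are $0$ and the two roots of $\ell^2+2\nu\ell-(k-1)|\mu|^2$. One root is negative. By \eqref{res}, the other equals $1$ when $\delta=0$.

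At first order in $\zeta$, we have $p=1-2\delta\xi_*^k\eta_*\zeta+\dots$ and therefore
\[
N=1+\delta N_1\zeta+\dots,\qquad N_1=|z_*|^2-2\xi_*^k\eta_*>0 .
\]
Inserting $\xi=\xi_*+\xi_1\zeta+\dots$ in \eqref{osc} and using \eqref{res}, we find $-\delta\,\xi_1=\delta\,\omega N_1\xi_*^k$. We take
\[
\xi_1=-\omega N_1\xi_*^k<0,\qquad\eta_1=-(1+\nu)\xi_1/\omega
\]
for all small $\delta\ge0$, including $\delta=0$. Lemma \ref{Fuchs} now provides a solution $(z_\delta,p_\delta)$ of \eqref{zp} which is analytic near $\zeta=0$ and depends continuously on $\delta\ge0$. We continue it for $\zeta>0$.

\medskip\noindent{\bf Step 3. The layer.}
When $\delta=0$, we have $p=N=1$. In the variable $\log\zeta$, equation \eqref{osc} is then a damped oscillator with potential
\[
\Phi(\xi)=\tfrac12|\mu|^2\xi^2-\tfrac{\omega}{k+1}\xi^{k+1}.
\]
Since $\xi_1<0$, our solution leaves the local maximum $\xi_*$ on the side $\xi<\xi_*$. The energy $\frac12(D\xi)^2+\Phi(\xi)$ decreases strictly from the value $\Phi(\xi_*)$. Hence $\xi$ stays in the component of $\{\Phi<\Phi(\xi_*)\}$ that contains $0$. This component is bounded and contains no other critical point of $\Phi$. Consequently $z_0(\zeta)\to0$ as $\zeta\to\infty$, and $z_0$ never vanishes.

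Set $\eps=\min(\nu,\omega_0)/64$ and fix $\zeta_1$ with $|z_0(\zeta_1)|<\eps$. By continuity, there is $\delta_1>0$ such that, for $0<\delta\le\delta_1$, the solution exists on $[0,\zeta_1]$ with $p,j>0$, and
\[
0<|z_\delta(\zeta_1)|<\eps,\qquad|p_\delta(\zeta_1)-1|<1/8 .
\]

\medskip\noindent{\bf Step 4. The linear regime.}
Fix $0<\delta\le\delta_1$. Let $[\zeta_1,\zeta_*)$ be the maximal interval on which $|z|<\eps$, $1/2<p<2$, and $j>0$. On this interval $N\le2p\le4$, so that $|Dz-\mu z|\le4\eps|z|$. It follows that
\begin{equation}\label{lin}
-\tfrac32\nu\le D\log|z|\le-\tfrac12\nu,\qquad D\arg z\ge\tfrac12\omega_0 .
\end{equation}
Since $j>0$, we also have
\[
|Dp|\le2\delta\zeta|z|^{k+1}\le2p^2|z|^{k-1}\le8|z|,
\]
and hence $|p-p(\zeta_1)|\le16\eps/\nu\le1/4$. Thus only the condition $j>0$ can fail.

It does fail, for otherwise \eqref{lin} and $3\nu<1$ would give $\zeta|z|^2\to\infty$. So $\zeta_*=\zeta_*(\delta)$ is finite and $j(\zeta_*)=0$. By \eqref{jj} this zero is simple, so $\zeta_*$ is continuous in $\delta$. Moreover, $\delta\zeta_*|z(\zeta_*)|^2=p(\zeta_*)^2$ implies $\zeta_*\ge1/(4\delta\eps^2)$.

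\medskip\noindent{\bf Step 5. The phase at the center.}
Choose $\arg z_\delta(\zeta_1)$ continuously for $\delta\in[0,\delta_1]$, and continue it in $\zeta$. The function $\delta\mapsto\arg z_\delta(\zeta_*(\delta))$ is continuous on $(0,\delta_1]$. By \eqref{lin}, it is at least $\frac12\omega_0\log(1/\delta)-C$. It therefore takes a value in $2\pi\mathbb Z$ for infinitely many $\delta$, and each such $\delta$ gives \eqref{match}.
\end{proof}

\section{Persistence under lower-order couplings}\label{sec3}

\subsection{A general system}

Let $h$ take values in $\RR^d$, $d\ge0$, and let $\Lambda_0$ be a diagonal matrix with entries in $\{-1,0,1\}$. We identify $\CC$ with $\RR^2$ and consider
\begin{equation}\label{gen}
\begin{aligned}
(\del_t-\del_x)u&=-ic\big(\Re(u\bar v)\big)^kv+R_1(u,v,h),\\
(\del_t+\del_x)v&=-ic\big(\Re(u\bar v)\big)^ku+R_2(u,v,h),\\
\del_th+\Lambda_0\del_xh&=R_3(u,v,h),
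\end{aligned}
\end{equation}
where $R_1,R_2,R_3$ are arbitrary real polynomial maps of degree at most $2k$. Let $\omega,U,V$ be given by Proposition \ref{prop-prof}.

\begin{proposition}[Persistence of the singularity]\label{prop-pers}
Let $h_0,h_1\in\RR^d$. There is $\theta>0$ such that, for every small $T>0$, the system \eqref{gen} has a smooth solution in $\{0<\tau\le T,\ |x|\le\tau\}$ satisfying
\begin{equation}\label{hdata}
h(-T,x)=h_0+h_1\int_0^x\big(|u|^2+|v|^2\big)(-T,x')\,dx'
\end{equation}
and
\[
\big|\tau^{-\mu}(u,v)-(U,V)(x/\tau)\big|+\tau^\nu|h|\lesssim(\tau/T)^\theta,
\]
with a constant independent of $T$.
\end{proposition}

\subsection{Similarity variables and the linear flow}

Set $\vartheta=\log(T/\tau)$, $y=x/\tau$, and
\[
W=(W_1,W_2,W_3)=(\tau^{-\mu}u,\tau^{-\mu}v,\tau^\nu h).
\]
With $\Lambda=\operatorname{diag}(-1,1,\Lambda_0)$, the system \eqref{gen} becomes
\begin{equation}\label{sim}
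\del_\vartheta W+(y+\Lambda)\del_yW=F(W)+G(\tau,W),\qquad|y|\le1,
\end{equation}
where
\[
F(W)=\big(\mu W_1-iSW_2,\ \mu W_2-iSW_1,\ -\nu W_3\big),\qquad S=c\big(\Re(W_1\overline{W_2})\big)^k.
\]
A monomial of degree $m\le2k$ in $R_i$ acquires a factor of modulus $\tau^{1+\nu-m\nu}\le\tau^\nu$. Hence $G$ is a polynomial in $W$ whose coefficients are $O(\tau^\nu)$. The function $W_*=(U,V,0)$ is a stationary solution of \eqref{sim} with $G=0$, and we set $B(y)=F'(W_*(y))$.

The transport equation $\del_\vartheta w+(y+\Lambda)\del_yw=0$ needs no boundary condition on $[-1,1]$. Its solution operator is
\[
(\Tcal_0(\vartheta)w)_i(y)=w_i\big(-\Lambda_i+e^{-\vartheta}(y+\Lambda_i)\big).
\]
This is a strongly continuous semigroup on each $H^m=H^m(-1,1)$, and
\begin{equation}\label{T0}
\|\del_y^m\Tcal_0(\vartheta)w\|_{L^2}\le e^{(1/2-m)\vartheta}\|\del_y^mw\|_{L^2},\qquad\|\Tcal_0(\vartheta)w\|_{L^\infty}\le\|w\|_{L^\infty}.
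\end{equation}
Multiplication by $B$ is bounded on $H^m$. Therefore $\del_\vartheta w+(y+\Lambda)\del_yw=Bw$ also defines a strongly continuous semigroup $\Tcal(\vartheta)$ on each $H^m$. Fix an integer $m_0\ge\|B\|_{L^\infty}+3$.

\begin{lemma}[Spectral splitting]\label{split}
There are $0<\theta_1<\theta<\theta_2<\nu$ and a bounded projection $P_u$ of finite rank on $H^{m_0}$, commuting with $\Tcal$, such that $\Tcal$ is invertible on its range and, with $P_s=1-P_u$,
\[
\|\Tcal(\vartheta)P_s\|\lesssim e^{-\theta_2\vartheta},\qquad\|\Tcal(-\vartheta)P_u\|\lesssim e^{\theta_1\vartheta},\qquad\vartheta\ge0 .
\]
Moreover, $P_u(0,0,w_3)=0$ for all $w_3$, and the range of $P_u$ consists of smooth functions whose third component vanishes.
\end{lemma}

\begin{proof}
Let $m\ge m_0$. We differentiate the equation $m$ times and use \eqref{T0}, Duhamel's formula, and Gronwall's inequality. The terms in which a derivative falls on $B$ are controlled in $H^{m-1}$, so that
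\[
\|\Tcal(1)w\|_{H^m}\le\tfrac14\|w\|_{H^m}+C_m\|w\|_{H^{m-1}} .
\]
The embedding $H^m\subset H^{m-1}$ is compact. Hence there is an orthogonal projection $\Pi$ of finite rank in $H^m$ with $\|\Tcal(1)(1-\Pi)\|<1/2$. Outside the closed disc of radius $1/2$, the spectrum of the complexification of $\Tcal(1)$ thus consists of isolated eigenvalues of finite multiplicity.

Choose $\theta\in(0,\nu)$ such that the circle of radius $e^{-\theta}>1/2$ misses the spectrum on $H^{m_0}$. Let $P_u$ be the Riesz projection associated with the exterior of this circle. The two bounds follow from the spectral radius formula.

An eigenvalue on $H^m$ is also an eigenvalue on $H^{m_0}$, so the circle misses the spectrum on $H^m$ as well. The two Riesz projections agree on $H^m$. Since $H^m$ is dense in $H^{m_0}$ and $P_u$ has finite rank, the range of $P_u$ lies in $H^m$, for every $m$.

Finally, $\Tcal$ is block diagonal and acts on the third component as $e^{-\nu\vartheta}\Tcal_0(\vartheta)$. By \eqref{T0}, this operator has norm $O(e^{-\nu\vartheta})$, so $P_u$ vanishes on that block.
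\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Proposition \ref{prop-pers}]
Write $W=W_*+w$ and
\[
\Ncal(\vartheta,w)=F(W_*+w)-F(W_*)-Bw+G(Te^{-\vartheta},W_*+w).
\]
Since $H^{m_0}$ is an algebra, on its ball of radius $\varrho\le1$ we have
\[
\|\Ncal(\vartheta,w)\|\lesssim\|w\|^2+T^\nu e^{-\nu\vartheta},\qquad
\|\Ncal(\vartheta,w)-\Ncal(\vartheta,\tilde w)\|\lesssim(\varrho+T^\nu)\|w-\tilde w\| .
\]
Condition \eqref{hdata} reads $w_3(0)=\Theta(w(0))$, where
\[
\Theta(w)=T^\nu h_0+T^{1-\nu}h_1\int_0^y\big(|U+w_1|^2+|V+w_2|^2\big)\,dy'.
\]
On the same ball, the size and the Lipschitz constant of $\Theta$ are $O(T^\nu)$. Consider the equation
\begin{equation}\label{LP}
\begin{aligned}
w(\vartheta)=\Tcal(\vartheta)\big(0,0,\Theta(w(0))\big)&+\int_0^\vartheta\Tcal(\vartheta-\vartheta')P_s\Ncal(\vartheta',w(\vartheta'))\,d\vartheta'\\
&-\int_\vartheta^\infty\Tcal(\vartheta-\vartheta')P_u\Ncal(\vartheta',w(\vartheta'))\,d\vartheta'
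\end{aligned}
\end{equation}
for continuous paths with $\sup_{\vartheta\ge0}e^{\theta\vartheta}\|w(\vartheta)\|_{H^{m_0}}\le\varrho$. By Lemma \ref{split}, the right-hand side has norm $O(\varrho^2+T^\nu)$ and Lipschitz constant $O(\varrho+T^\nu)$. It is a contraction once $\varrho$, and then $T$, are small.

The fixed point gives a solution of \eqref{sim} with the claimed decay. Its initial value $w(0)$ is the sum of $(0,0,\Theta(w(0)))$ and an element of the range of $P_u$. Hence \eqref{hdata} holds and $w_1(0),w_2(0)$ are smooth, and then so is $w_3(0)$. A bounded solution of a semilinear system with smooth data is smooth, which completes the proof.
\end{proof}

\section{Blow-up from smooth data}\label{sec4}

\subsection{The nonlinear Dirac equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $c$ be the leading coefficient of $f$. Then \eqref{1D} has the form \eqref{gen} with $d=0$, since the other terms have degree at most $2k-1$. Proposition \ref{prop-pers} and \eqref{planar} give a smooth solution of \eqref{NLD} in $\{0<\tau\le T,\ |x^1|\le\tau\}$. After a time translation it satisfies \eqref{asym}, with $\Psi=2^{-1/2}(Ve+U\beta e)$.

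Its data at $\tau=T$ are $O(T^{-\nu})$. We extend them smoothly in $x^1$ with the same bound, and multiply by a cut-off that equals $1$ on $\{|x|\le T\}$ and is supported in $\{|x|<2T\}$. The resulting $\psi_0$ satisfies $\|\psi_0\|_{L^2}^2\lesssim T^{n-1/k}$, which tends to $0$ with $T$.

By finite speed of propagation, the solution with data $\psi_0$ agrees with the planar solution in the cone $\{|x|\le\tau\}$ for as long as it exists. Since $\Psi(0)\ne0$, its lifespan is at most $T$.
\end{proof}

\subsection{The Higgs model}

From now on $n=3$, and we use the Dirac representation
\[
\beta=\begin{pmatrix}I_2&0\\0&-I_2\end{pmatrix},\qquad\alpha^j=\begin{pmatrix}0&\sigma^j\\\sigma^j&0\end{pmatrix},
\]
where $\sigma^j$ are the Pauli matrices. We fix a unit vector $\chi\in\CC^2$ with $\sigma^1\chi=\chi$.

\begin{proof}[Proof of Theorem \ref{thm2}]
{\bf Step 1. The planar system.}
Take $e=2^{-1/2}(\chi,\chi)$ in \eqref{planar}. Since $\chi^*\sigma^2\chi=\chi^*\sigma^3\chi=0$, we have $\psi^*\alpha^2\psi=\psi^*\alpha^3\psi=0$. It is therefore consistent to let all fields depend only on $(t,x^1)$, with $A=(A_1,0,0)$ and $E=(E_1,0,0)$.

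Introduce $\Pi_\pm=(\del_t\pm D_1)\phi$, and let $Q$ denote the right-hand side of the scalar equation in \eqref{Higgs}. The bosonic evolution equations become
\begin{gather*}
\del_t\phi=\tfrac12(\Pi_++\Pi_-),\qquad(\del_t\mp D_1)\Pi_\pm=Q\pm iqE_1\phi,\qquad\del_tA_1=-E_1,\\
\del_tE_1=-q\Big(\tfrac12\big(|v|^2-|u|^2\big)+\Im\big(\bar\phi\,(\Pi_+-\Pi_-)\big)\Big).
\end{gather*}
All terms involving the bosons have degree at most $3\le2k$. Together with the Dirac equation, this is a system of the form \eqref{gen} for $h=(\phi,\Pi_+,\Pi_-,A_1,E_1)$. We apply Proposition \ref{prop-pers} with the data
\[
\phi=\phi_0,\qquad\Pi_\pm=0,\qquad A_1=0,\qquad E_1=\frac q2\int_0^x\big(|u|^2+|v|^2\big)\,dx' .
\]
The quantity $\Pi_+-\Pi_--2D_1\phi$ vanishes initially and has zero time derivative. The same then holds for the difference of the two sides of the constraint in \eqref{Higgs}. We obtain a solution of \eqref{Higgs} in $\{0<\tau\le T,\ |x^1|\le\tau\}$ which satisfies \eqref{asym}.

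\medskip\noindent{\bf Step 2. Compactly supported data.}
Extend and cut off the data for $\psi$ and $E$ as in the proof of Theorem \ref{thm1}. Keep $\phi=\phi_0$ and $A=0$, and set
\[
\del_t\phi=i\,\frac{q|\psi|^2-\operatorname{div}E}{2q|\phi_0|^2}\;\phi_0 .
\]
The constraint now holds on $\RR^3$. This function $\del_t\phi$ is compactly supported and vanishes for $|x|\le T$, so the data are unchanged in that ball.

In the unknowns $(\psi,\phi,\del_t\phi,D_j\phi,A,E,\operatorname{curl}A)$, the system \eqref{Higgs} is semilinear and symmetric hyperbolic, with speeds at most $1$. Any smooth solution with these data thus agrees with the planar one in $\{|x|\le\tau\}$, and it cannot be global.
\end{proof}

\section{A self-similar solution of the cubic equation}\label{sec5}

\subsection{Spherical symmetry}

Let $r=|x|$ and let $f(\xi)=M+c\,\xi$. We use the classical ansatz
\begin{equation}\label{radial}
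\psi=\frac1{2r}\begin{pmatrix}(u+v)\,\chi\\(v-u)\,r^{-1}x_j\sigma^j\chi\end{pmatrix},\qquad\psi^*\beta\psi=\frac{\Re(u\bar v)}{r^2},
\end{equation}
with $u,v$ functions of $(t,r)$. Equation \eqref{NLD} becomes
\begin{equation}\label{rad}
(\del_t-\del_r)u=-\Big(\frac1r+if\Big)v,\qquad(\del_t+\del_r)v=\Big(\frac1r-if\Big)u,\qquad f=M+c\,\frac{\Re(u\bar v)}{r^2}.
\end{equation}
Conjugating $(u,v)$ changes $(M,c)$ into $(-M,-c)$, and multiplying $(u,v)$ by a constant changes $|c|$. It therefore suffices to treat one positive value of $c$. We take $c=\omega$, where $\omega>0$ will be small, and from now on
\[
\mu=\tfrac12+i\omega,\qquad y=r/\tau .
\]
When $M=0$, the pair $(u,v)=\tau^\mu(U,V)(y)$ solves \eqref{rad} if and only if
\begin{equation}\label{cprof}
(1-y)U'=-\mu U+\Big(\frac1y+iS\Big)V,\qquad(1+y)V'=\mu V+\Big(\frac1y-iS\Big)U,\qquad S=\omega\,\frac{\Re(U\bar V)}{y^2}.
\end{equation}

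Given $\kappa\in(1/2,1)$, we say that a pair $(U,V)$ is {\bf $\kappa$-admissible} if the following two conditions hold.
\begin{itemize}
\item We have $U=yG+y^2F$ and $V=yG-y^2F$, with $G,F$ real-analytic functions of $y^2\in[0,1)$.
\item Near $y=1$, each $h\in\{U,V\}$ satisfies
\begin{equation}\label{adm}
|h(y)-h(1)|+(1-y)|h'(y)|+(1-y)^2|h''(y)|\lesssim(1-y)^\kappa .
\end{equation}
\end{itemize}
The associated spinor at $\tau=1$ is $(G\chi,-Fx_j\sigma^j\chi)$, which is smooth in the open unit ball. It has a compactly supported extension in $L^\infty\cap H^s(\RR^3)$ for every $s<\kappa+1/2$. Indeed, extend $U$ and $V$ by constants for $y>1$ and cut off. By \eqref{adm} and interpolation, the piece of $h-h(1)$ localized at $1-y\simeq2^{-m}$ has $H^s$ norm $O(2^{-m(\kappa+1/2-s)})$.

\begin{proposition}[Profiles for the cubic equation]\label{prop-cubic}
For every small $\omega>0$, there exist $\kappa\in(1/2,1)$ and a $\kappa$-admissible solution of \eqref{cprof} with $G(0)\ne0$. On $[1/2,1]$, it is bounded independently of $\omega$.
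\end{proposition}

\subsection{The shooting argument}

\begin{proof}
{\bf Step 1. Solutions regular at the center.}
With $\zeta=y^2$ and $D=\zeta\,d/d\zeta$, the system \eqref{cprof} reads
\begin{equation}\label{GF}
2DG-2\zeta DF=\zeta(2-\mu-iS)F,\qquad2DF-2DG=(1-\mu+iS)G-3F,
\end{equation}
where $S=\omega(|G|^2-\zeta|F|^2)$. At $\zeta=0$, there is an equilibrium with $G=a$ for each $a>0$, and the eigenvalues of its linearization are $0$ and $-3/2$. Lemma \ref{Fuchs} gives an analytic solution with $G(0)=a$, which depends continuously on $(a,\omega)$.

Write $y=\tanh\rho$ and $\eps=e^{-\rho}=\sqrt{(1-y)/(1+y)}$. When $\omega=0$, the system is linear, and one checks that this solution is
\begin{equation}\label{free}
U=\frac{2a}3\sqrt{1+y}\;\frac{(1-\eps)(2+\eps)}{1+\eps},\qquad V=\frac{2a}3\sqrt{1+y}\;\frac{(1-\eps)(1+2\eps)}{1+\eps}.
\end{equation}
In particular $|V(1)|^2=8a^2/9$. We restrict $a$ to the interval $[a_-,a_+]$ on which $8a^2/9$ runs from $1/2$ to $2$.

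For small $\omega$, the solution exists and is uniformly bounded on $[0,1/2]$. On $[1/2,1)$, as long as $|S|\le1$, we have
\[
(1-y)|U|'\le-\tfrac12|U|+3|V|,\qquad|V|'\le|V|+3|U| .
\]
The first inequality gives $|U(y)|\le|U(1/2)|+6\sup_{[1/2,y]}|V|$. The second then bounds $U$ and $V$ uniformly, by Gronwall's inequality. Hence $|S|\lesssim\omega$, and for small $\omega$ the solution exists on $[0,1)$ with uniform bounds. By \eqref{cprof}, $V$ is uniformly Lipschitz up to $y=1$. Therefore
\[
p=p(a,\omega):=|V(1)|^2
\]
is continuous in $(a,\omega)$.

\medskip\noindent{\bf Step 2. The two modes at the cone.}
Set $\xi+i\eta=U\bar V$ and $N=(1+y)|V|^2+(1-y)|U|^2$. With a dot denoting $d/d\rho=(1-y^2)\,d/dy$, we deduce from \eqref{cprof} that
\begin{equation}\label{xieta}
\dot\xi=-y\xi+2\omega\eta+\frac Ny,\qquad\dot\eta=-y\eta+\omega\Big(\frac N{y^2}-2\Big)\xi .
\end{equation}
By Step 1, $N=2p+O(e^{-2\rho})$ uniformly in the parameters.

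Suppose that $p\ge1$, and write $p=1+b^2$ with $b\ge0$. For $\rho\ge1$ we obtain
\[
\dot\xi=-\xi+2\omega\eta+2p+O(e^{-2\rho}),\qquad\dot\eta=-\eta+2\omega b^2\xi+O(e^{-2\rho}).
\]
For small $\omega$ we have $2\omega b\le1/2$. The limiting system has the equilibrium
\[
\xi_\infty=\frac{2p}{1-4\omega^2b^2},\qquad\eta_\infty=2\omega b^2\xi_\infty .
\]
The combinations $\ell_\pm=(\eta-\eta_\infty)\pm b(\xi-\xi_\infty)$ satisfy
\begin{equation}\label{ell}
\dot\ell_\pm=-(1\mp2\omega b)\,\ell_\pm+O(e^{-2\rho}).
\end{equation}
The limit
\[
\Gamma(a,\omega):=\lim_{\rho\to\infty}e^{(1-2\omega b)\rho}\,\ell_+(\rho)
\]
therefore exists, and the convergence is uniform. Thus $\Gamma$ is continuous on the set $\{p\geq1\}$.

\medskip\noindent{\bf Step 3. A change of sign.}
When $\omega=0$, we have $\eta=0$, and \eqref{free} gives
\begin{equation}\label{signs}
\xi=2p\Big(1-\frac32\eps+O(\eps^2)\Big),\qquad\frac N{y^2}=2p\Big(1+\frac{2\eps^2}{(1+\eps)^4}\Big).
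\end{equation}
At $a=a_+$ we have $p=2$ and $b=1$, so $\Gamma(a_+,0)=-6$. By continuity, $\Gamma(a_+,\omega)<0$ for small $\omega$.

Let $a_0(\omega)$ be the largest $a\in[a_-,a_+]$ with $p(a,\omega)=1$. It exists for small $\omega$, and $a_0(\omega)\to a_0(0)$ as $\omega\to0$. At this value $b=0$ and $\ell_+=\eta$. Integrating the second equation in \eqref{xieta}, with $\eta=0$ at $\rho=0$, we find
\[
\Gamma(a_0(\omega),\omega)=2\lim_{\rho\to\infty}\eta\cosh\rho=2\omega\int_0^\infty\Big(\frac N{y^2}-2\Big)\,\xi\cosh\rho\;d\rho .
\]
The integrand is $O(e^{-\rho})$ uniformly in $\omega$. As $\omega\to0$, the integral therefore converges to its value for the solution \eqref{free} with $p=1$. That value is positive, by \eqref{signs} and since $\xi=UV>0$. Hence $\Gamma(a_0(\omega),\omega)>0$ for small $\omega>0$.

Since $p>1$ on $(a_0(\omega),a_+]$, there exists $a$ in this interval with $\Gamma(a,\omega)=0$ and $b>0$.

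\medskip\noindent{\bf Step 4. Regularity.}
For this value of $a$, \eqref{ell} gives $\ell_+=O(e^{-2\rho})$ and $\ell_-=O(e^{-(1+2\omega b)\rho})$. Since $b>0$, it follows that
\[
U\bar V=\xi_\infty+i\eta_\infty+O\big((1-y)^\kappa\big),\qquad\kappa=\tfrac12+\omega b\in(\tfrac12,1).
\]
As $V$ is Lipschitz and $V(1)\neq0$, we obtain $U=U(1)+O((1-y)^\kappa)$.

The right-hand side of the first equation in \eqref{cprof} thus has a limit at $y=1$. This limit is zero, because $U$ is bounded. Hence $(1-y)U'=O((1-y)^\kappa)$. Differentiating \eqref{cprof} once more gives the remaining bounds in \eqref{adm}.
\end{proof}

\section{Blow-up for the cubic equation}\label{sec6}

We fix a small $\omega>0$ and the profile of Proposition \ref{prop-cubic}, now denoted by $(U_0,V_0)$. We set $s_0=\kappa+1/2$, and we fix $s\in(1,s_0)$ and $M\in\RR$.

\subsection{Corrections due to the mass}

\begin{lemma}\label{corr}
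There are $\kappa$-admissible pairs $(U_j,V_j)$, $j\ge1$, such that $\sum_{j\ge0}\tau^{\mu+j}(U_j,V_j)(y)$ solves \eqref{rad} as a formal series in $\tau$.
\end{lemma}

\begin{proof}
We argue by induction on $j$. The equation for $(U_j,V_j)$ is the linearization of \eqref{cprof} at $(U_0,V_0)$, with $\mu$ replaced by $\mu+j$, and with a source that is polynomial in the earlier terms. In the form \eqref{GF}, its eigenvalues at $\zeta=0$ are again $0$ and $-3/2$. Lemma \ref{Fuchs} gives an analytic solution with $G_j(0)=0$. It extends to $[0,1)$ since the equation is linear.

On $[1/2,1)$, the system has the form
\[
(1-y)U_j'=-K_jU_j+B_1V_j+g_1,\qquad V_j'=B_2U_j+B_3V_j+g_2 .
\]
Here the real-linear coefficients $K_j,B_i$ and the sources $g_i$ satisfy \eqref{adm}, and
\[
K_jZ=(\mu+j)Z-i\omega y^{-2}\Re(Z\bar V_0)\,V_0 .
\]
Since $\omega$ is small, $\Re(\bar ZK_jZ)\ge j|Z|^2$ for all $j\geq1$. As in Step 1 of the proof of Proposition \ref{prop-cubic}, it follows that $U_j$ is bounded and that $V_j$ is Lipschitz.

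Let $Z=U_j-K_j(1)^{-1}\big(B_1(1)V_j(1)+g_1(1)\big)$. Then
\[
(1-y)|Z|'\le-j|Z|+C(1-y)^\kappa .
\]
Since $j>\kappa$, this gives $Z=O((1-y)^\kappa)$. The bounds on the derivatives follow from the equations.
\end{proof}

Let $\Psi_j\in L^\infty\cap H^s(\RR^3)$ be a compactly supported extension of the spinor associated with $(U_j,V_j)$, and define
\[
\psi_J=\sum_{j=0}^J\tau^{\mu-1+j}\,\Psi_j(x/\tau),\qquad\Ncal(\psi)=M\beta\psi+\omega(\psi^*\beta\psi)\beta\psi .
\]
Let $\mathcal E_J$ be the sum of those terms in the expansion of $\Ncal(\psi_J)$ that carry a factor $\tau^{\mu-2+j}$ with $j>J$. By Lemma \ref{corr},
\begin{equation}\label{app}
(\del_t+\alpha^j\del_j)\psi_J=-i\big(\Ncal(\psi_J)-\mathcal E_J\big)\qquad\text{in }\{|x|<\tau\}.
\end{equation}
Recall that $L^\infty\cap H^s$ is an algebra, with
\begin{equation}\label{prod}
\|h_1h_2\|_{H^s}\lesssim\|h_1\|_{L^\infty}\|h_2\|_{H^s}+\|h_1\|_{H^s}\|h_2\|_{L^\infty}.
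\end{equation}
For $\tau$ small, depending on $J$, we therefore have
\begin{equation}\label{sizes}
\|\psi_J\|_{L^\infty}\le C\tau^{-1/2},\qquad\|\psi_J\|_{H^s}\le C\tau^{1-s},\qquad\|\mathcal E_J\|_{H^s}\le C_J\tau^{J+1-s},
\end{equation}
where $C$ does not depend on $J$.

\subsection{The remainder}

We use the Strichartz estimate in $\RR^3$, which states that
\[
\|e^{\pm it|\nabla|}h\|_{L^p_tL^\infty_x}\lesssim R^{3/2-1/p}\|h\|_{L^2}
\]
for $p>2$ and $h$ with frequencies of size $R$. On an interval $I$ with $|I|\le1$, we apply it with $p$ close to $2$ to the frequencies $R\ge1/|I|$, and we use Bernstein's inequality for the lower frequencies. If $(\del_t+\alpha^j\del_j)\varphi=\mathcal F$ and $t_0\in I$, we obtain
\begin{equation}\label{Str}
\|\varphi\|_{L^\infty(I;H^s)}+|I|^{1-s}\|\varphi\|_{L^2(I;L^\infty)}\lesssim\|\varphi(t_0)\|_{H^s}+\|\mathcal F\|_{L^1(I;H^s)} .
\end{equation}
The estimates \eqref{prod} and \eqref{Str} also give the local theory of \cite{EV}: data in $H^s$ have a unique solution in $C_tH^s\cap L^2_tL^\infty_x$, on an interval whose length depends only on their norm.

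\begin{proof}[Proof of Theorem \ref{thm3}]
{\bf Step 1. Solving backward from the singularity.}
On $[-T,0]\times\RR^3$, we solve
\begin{equation}\label{rem}
(\del_t+\alpha^j\del_j)\varphi=-i\big(\Ncal(\psi_J+\varphi)-\Ncal(\psi_J)+\mathcal E_J\big),\qquad\varphi|_{t=0}=0 .
\end{equation}
We work in the unit ball for the norm
\[
\|\varphi\|_*=\sup_{0<\tau\le T}\tau^{-J}\Big(\|\varphi\|_{L^\infty(I_\tau;H^s)}+\tau^{1-s}\|\varphi\|_{L^2(I_\tau;L^\infty)}\Big),\qquad I_\tau=(-\tau,0).
\]
By \eqref{Str}, it suffices to estimate the right-hand side of \eqref{rem} in $L^1(I_\tau;H^s)$. The error $\mathcal E_J$ contributes at most $C_JT^{1/2}\tau^J$.

By \eqref{prod} and \eqref{sizes}, the part of the cubic term that is linear in $\varphi$ contributes at most
\[
C\int_{I_\tau}\Big(|t|^{-1}\|\varphi(t)\|_{H^s}+|t|^{1/2-s}\|\varphi(t)\|_{L^\infty}\Big)\,dt .
\]
The first term is bounded by $CJ^{-1}\tau^J\|\varphi\|_*$. We split the second at $|t|=(1-J^{-1/2})\tau$. We use the Cauchy--Schwarz inequality on the outer interval and on dyadic pieces of the inner one. This bounds the second term by
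\[
C\big(J^{-1/4}+(1-J^{-1/2})^J\big)\,\tau^J\|\varphi\|_* .
\]
The mass term, and the terms that are quadratic or cubic in $\varphi$, contribute at most $C_JT\tau^J\|\varphi\|_*$.

The same estimates hold for differences. Taking first $J$ large and then $T$ small, we obtain a contraction, and hence a solution of \eqref{rem}.

\medskip\noindent{\bf Step 2. Conclusion.}
By \eqref{app} and \eqref{rem}, $\psi=\psi_J+\varphi$ solves \eqref{NLD} in the cone $\mathcal K=\{|x|<\tau\le T\}$. After decreasing $T$, we may assume that $\varphi(-T)\in L^\infty$. Let $\psi_0$ be the product of $\psi(-T)$ with a smooth cut-off that equals $1$ on $\{|x|\le T\}$. Then $\psi_0$ is bounded, compactly supported, and in $H^s$.

Suppose that its solution $\tilde\psi$ belonged to $C([-T,0];H^s)\cap L^2([-T,0];L^\infty)$. The flux of charge through the boundary of $\mathcal K$ has a favorable sign, so
\[
\frac d{dt}\|\psi-\tilde\psi\|_{L^2(|x|<\tau)}^2\lesssim\big(1+\|\psi\|_{L^\infty}^2+\|\tilde\psi\|_{L^\infty}^2\big)\|\psi-\tilde\psi\|^2_{L^2(|x|<\tau)} .
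\]
Hence $\tilde\psi=\psi$ in $\mathcal K$. Since $\Psi_0(0)\neq0$, we have $\|\psi_J\|_{L^\infty(|x|<\tau)}\gtrsim\tau^{-1/2}$, which is not square integrable in time. As $\varphi\in L^2_tL^\infty_x$, this is a contradiction.

The lifespan is therefore at most $T$. By the local theory, the $H^s$ norm tends to infinity at the end of the lifespan.
\end{proof}

\end{document}
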